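\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cH{\mathcal H}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cI{\mathcal I}
\def\fD{\mathfrak D}\def\sfl{\mathrm{sf}}\def\vt{\vartheta}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Mirror bundles and instantons from wall-crossing]{Mirror bundles and instantons on the four-torus from $2d$-$4d$ wall-crossing}
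\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mirror of a ramified special Lagrangian multi-section, of any degree and with simple branching, in a product of two flat two-tori. Its gradient trees form a matrix-valued scattering diagram. We prove that near the large complex structure limit this diagram converges and glues a stable holomorphic bundle on the mirror torus, as Fukaya proposed. The bundles attached to different phases are related by convergent $2d$-$4d$ wall-crossing transformations. We then solve the Riemann--Hilbert problem of Gaiotto--Moore--Neitzke for these transformations and show that its solution is a smooth anti-self-dual connection. This gives an exact formula for all instantons with a given smooth, simply branched spectral curve on a flat four-torus with small fibres.
\end{abstract}

\maketitle

\section{Introduction}

In the Strominger--Yau--Zaslow picture, mirror manifolds are dual torus fibrations $X\to B$ and $\check X\to B$. A Lagrangian multi-section of $X$ with a flat unitary line bundle should be mirror to a holomorphic vector bundle on $\check X$, and the bundle should be stable when the Lagrangian is special. For an unramified multi-section the bundle is a fibrewise Fourier transform \cite{LYZ}. In general this transform is singular over the branch locus and has to be corrected.

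Two recipes for the corrections have been proposed, one by Fukaya \cite{Fuk} and one by Gaiotto--Moore--Neitzke \cite{GMN2}. Fantini \cite{Fan}, building on Chan--Leung--Ma \cite{CLM}, found that the same group governs both: the extension of the tropical vertex group by matrices. Her theorem is local and formal. It starts from two walls and a trivial bundle over a contractible open set, and it produces power series. In this paper we show that on a compact flat four-torus both recipes converge and give the same bundles.

\subsection{Ramified multi-sections}

Fukaya proposed to correct the Fourier transform along gradient trees of the multivalued function which generates the Lagrangian. He worked out the model at a simple branch point, from which three walls emerge; see also \cite{Mar}. Suen used such corrections to construct toric vector bundles \cite{Su1,Su2}, and Chan--Ma--Suen studied smoothings of bundles built from tropical multi-sections \cite{CMS}. In the opposite direction, Nishinou \cite{Nis} and Datar--Jacob--Zhang \cite{DJZ} obtained special Lagrangian multi-sections as adiabatic limits of instantons.

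For curves in a cotangent bundle the gradient trees form the spectral networks of \cite{GMN3}. Their formal existence at generic phases is studied in \cite{Kuw,CN}. Over a compact base the walls are usually dense, so convergence is a real issue. Fenyes \cite{Fen} and Horn--M\"oller \cite{HM} prove convergence for $SL_2$, where walls never cross. In a torus fibration every Fourier mode has its own family of walls, and these cross and scatter already in rank two.

\subsection{Wall-crossing formulas and instantons}

Gaiotto--Moore--Neitzke predicted that $2d$-$4d$ wall-crossing transformations are the jumps of a Riemann--Hilbert problem whose solution is a smooth hyperholomorphic connection \cite[\S5.6, \S9]{GMN2}. This extends their proposal for hyperk\"ahler metrics \cite{GMN1}. In real dimension four a hyperholomorphic connection is an instanton.

Instantons on $T^4$ can be classified by spectral curves \cite{FMW}, but the connections themselves come from an existence theorem. As far as we know, no convergent formula has been available for those of non-constant curvature. A formal expansion around constant curvature solutions is given in \cite{GGP}.

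\subsection{Main results}

Let $B=\C/\Lambda_B$ and $F=\C/\Lambda$ be elliptic curves, with coordinates $z$ and $\lambda$. Let $\check F=\Hom(\Lambda,U(1))$, with the coordinate $w$ in which the characters are $e_m=\exp(m\bar w-\bar mw)$, $m\in\Lambda$. Set
\[
X=B\times F,\qquad \check X=B\times\check F,\qquad g_R=|dz|^2+R^{-2}|dw|^2 .
\]
For $\zeta\in\C$ let $\check X_\zeta$ be the complex torus whose $(0,1)$ vector fields are $\zeta\partial_z+R\partial_{\bar w}$ and $\partial_{\bar z}-R\zeta\partial_w$. The metric $g_R$ is K\"ahler on each $\check X_\zeta$. For $|\zeta|=1$, the torus $\check X_\zeta$ is the semi-flat mirror of $\big(X,\re(\zeta^{-1}d\lambda\wedge dz)\big)$, and $1/R$ plays the role of $\hbar$.

Throughout the paper $\Sigma\subset X$ is a smooth connected complex curve of genus $\mathsf g\ge2$. It is special Lagrangian for each of these symplectic forms. We assume that $\pi\colon\Sigma\to B$, of degree $r$, has only simple ramification points, with distinct images. We let $\cL$ be a flat unitary line bundle on the complement of these points, with holonomy $-1$ around each of them.

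Our first result carries out Fukaya's construction.

\begin{theorem}[Theorem \ref{thm:diagram}, Propositions \ref{prop:glue} and \ref{prop:stable}]
For all but countably many phases $\vt$, the three gradient lines leaving each branch point generate a unique consistent scattering diagram $\fD_\vt$. There is $R_0=R_0(\Sigma)$ such that, for $R\ge R_0$, $|\zeta|=1$ and $|\arg\zeta-\vt|<3\pi/8$, the path ordered products of $\fD_\vt$ converge. They glue the Fourier transform of $(\Sigma,\cL)$ to a holomorphic bundle of rank $r$ on all of $\check X_\zeta$. This bundle is slope stable.
\end{theorem}

The diagram changes at infinitely many phases. The bundle is unchanged if the local system on $\Sigma$ is corrected at the same time.

\begin{theorem}[Theorem \ref{thm:wcf}]
The families of bundles glued by $\fD_\vt$ and $\fD_{\vt'}$, $\vt<\vt'<\vt+\pi$, are identified by a pair $(K,S)$. Here $K$ is a symplectic transformation of local systems on $\Sigma$, and $S$ is a matrix. Both are convergent series in charges whose central charge has argument in $[\vt,\vt']$, and they satisfy the $2d$-$4d$ wall-crossing formula.
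\end{theorem}

For a holomorphic line bundle $\cN$ on $\Sigma$ let $\FM(\cN)=(\pi\times\mathrm{id})_*(\cN\otimes\mathcal P)$ be its Fourier--Mukai transform on $\check X_0$, where $\mathcal P$ is the Poincar\'e bundle of $F\times\check F$. It has degree zero when $\deg\cN=\mathsf g-1$. Our main result is the prediction of Gaiotto--Moore--Neitzke for these bundles.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
For $R\ge R_0$ and every $\cL$, the Riemann--Hilbert problem with jumps $(K,S)$ has a solution $(\xi,Y)$. It determines a smooth anti-self-dual connection on $(\check X,g_R)$, whose holomorphic bundles on the $\check X_\zeta$, $\zeta\neq0$, are glued by the diagrams $\fD_\vt$. For every $\cN\in\mathrm{Pic}^{\mathsf g-1}(\Sigma)$ the Hermitian--Einstein metric of $\FM(\cN)$ arises in this way. Relative to the semi-flat metric it equals
\[
h=Y(\zeta=\infty)^{-1}\,Y(\zeta=0).
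\]
\end{theorem}

Outside discs of radius $O(R^{-2/3})$ around the branch points, $(\xi,Y)$ is obtained by iterating the integral equations \eqref{eq:integral}. We use wall-crossing in its form for sectors, as in \cite{Bri}, and we do not prove integrality of the BPS indices of individual rays. Fibrations with singular fibres are not treated.

\subsection{Plan of the paper}

Section \ref{sec:prelim} introduces the semi-flat bundle, charges and scattering diagrams. In Section \ref{sec:trees} we construct $\fD_\vt$ and bound the number of gradient trees. In Section \ref{sec:glue} we glue the bundles, and in Section \ref{sec:wcf} we compare different phases. Section \ref{sec:inst} contains the proof of Theorem \ref{thm:intro} and the proof of stability.

\section{Preliminaries}\label{sec:prelim}

\subsection{The semi-flat bundle}

\begin{notation}
Let $\Delta\subset B$ be the set of branch points and $B^\circ=B\setminus\Delta$. Let $\hat\Sigma\subset B\times\C$ be the preimage of $\Sigma$, on which $\Lambda$ acts by translations. Near $b\in\Delta$ we use a coordinate $x$ such that the two ramified sheets are $\lambda\,dz=\lambda_0\,dz\pm x^{1/2}dx$, with $\lambda_0$ holomorphic. The letters $C,c,\delta$ denote positive constants which may change from line to line. They never depend on $\cL$, on the phases or on $R$.
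\end{notation}

The curve $\Sigma$ is ample, so $H_1(\Sigma,\Z)\to H_1(X,\Z)$ is onto by the Lefschetz theorem. Hence $\hat\Sigma$ is connected and $H_1(\hat\Sigma,\Z)\to H_1(B,\Z)$ is onto.

To a connection $\nabla$ on a bundle over $\check X$ we attach the operators
\[
\nabla_\zeta=(\nabla_z+R\zeta^{-1}\nabla_{\bar w})\,dz+(\nabla_{\bar z}-R\zeta\nabla_w)\,d\bar z,\qquad\zeta\in\C^* .
\]
Thus $\nabla_\zeta$ is the $(0,1)$ part of $\nabla$ on $\check X_\zeta$. The connection is anti-self-dual if and only if $\nabla_\zeta^2=0$ for all $\zeta$.

The \emph{semi-flat bundle} $E^\sfl$ is the Hermitian bundle of rank $r$ on $B^\circ\times\check F$ defined as follows. A smooth section over $\{z\}\times\check F$ is a rapidly decreasing family $(s_p\in\cL_p)$, indexed by the points $p\in\hat\Sigma$ over $z$, and $e_m$ acts by the translation $p\mapsto p+m$. After choosing local lifts of the sheets to $\hat\Sigma$, the bundle $E^\sfl$ is the pull-back of $\pi_*\cL$, and the $s_p$ are Fourier coefficients. Its connection $\nabla^\sfl$ is $\nabla^\cL$ along $B$, while $\nabla^\sfl_{\bar w}=\lambda$ and $\nabla^\sfl_w=-\bar\lambda$. Therefore
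\[
\nabla^\sfl_\zeta=\nabla^\cL+\eta_\zeta,\qquad \eta_\zeta=R\,(\zeta^{-1}\lambda\,dz+\zeta\,\bar\lambda\,d\bar z).
\]

Let $\cN(\cL)$ be the sheaf of holomorphic sections of $\cL$ which are $O(|x|^{-1/4})$ at the ramification points. Its square is $\cL^2$ twisted by the ramification divisor, so it has degree $\mathsf g-1$. The map $\cL\mapsto\cN(\cL)$ is an isomorphism of torsors over the Jacobian. Over $B^\circ$ the bundle $\FM(\cN(\cL))$ is $E^\sfl$, with the $(0,1)$ part of $\nabla^\sfl$ on $\check X_0$.

We shall vary $\eta_\zeta$. A closed $1$-form $\eta$ on $\hat\Sigma$ is \emph{admissible} if $m^*\eta-\eta=\pi^*\tau(m)$ for all $m\in\Lambda$, where $\tau(m)$ is a constant $1$-form on $B$. The operator $D=D_\eta=\nabla^\cL+\eta$ on $E^\sfl$ then satisfies the Leibniz rule with $De_m=\tau(m)e_m$. If $\re\tau$ is nondegenerate, $D$ is a holomorphic structure over a complex torus $\check X_\eta$. We call a section \emph{flat} if $D$ kills it.

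\begin{lemma}\label{lem:H}
There is a finite dimensional space $\cH$ of real admissible forms with the following properties. It is a complement to $dC^\infty(\Sigma)$. It is spanned by forms with integral periods on $\hat\Sigma$. Its elements are pulled back from $B$ near each point over $\Delta$, and those with $\tau=0$ vanish there.
\end{lemma}

\begin{proof}
Extend $\tau$ real-linearly to $\C$. The form $\eta-\tau(\lambda)$ descends to $\Sigma$. Hence $\tau$ occurs exactly when the constant $2$-form $d(\tau(\lambda))$ has integral zero on $\Sigma$, which is a rational condition. Let $\tau$ be integral and satisfy it. The line bundle on $X$ with factors of automorphy $\exp(2\pi i\int^z\tau(m))$ has degree zero on $\Sigma$. A unit section is a map $u\colon\hat\Sigma\to U(1)$, and $d\log u/2\pi i$ is admissible with integral periods.

Take these forms for a basis of the possible $\tau$, together with an integral basis of $H^1(\Sigma)$. Subtract exact forms so that they all vanish near one chosen lift of each point of $\pi^{-1}(\Delta)$.
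\end{proof}

We write $\cH_0\cong H^1(\Sigma,\C)$ for the complexification of the subspace $\tau=0$. We only consider the forms
\begin{equation}\label{eq:eta}
\eta=t\,\lambda\,dz+t'\,\bar\lambda\,d\bar z+\xi,\qquad t,t'\in\C,\quad \xi\in\cH\otimes\C,
\end{equation}
and we write $t+\bar t'=Te^{-i\varphi}$ with $T>0$. Then $\re\eta=T\re(e^{-i\varphi}\lambda\,dz)+\re\xi$. For $\eta_\zeta$ we have $T=R(|\zeta|+|\zeta|^{-1})$ and $\varphi=\arg\zeta$.

\subsection{Charges}

A \emph{charge} at $z\in B^\circ$ is a path $a$ in $\hat\Sigma$ from $p$ to $q$, both over $z$, whose projection is null-homologous in $B$. Paths avoid the ramification points. They are taken up to homology in the complement of these points, and up to translation by $\Lambda$. The charge is \emph{closed} if $p=q$, and \emph{open} otherwise. Charges can be transported along paths in $B^\circ$. We set
\[
Z_a=\int_a\lambda\,dz,\qquad\lambda_a=\lambda(q)-\lambda(p),\qquad\text{so that}\quad dZ_a=\lambda_a\,dz .
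\]
If $a$ is open and $\lambda_a$ is small, then $p$ and $q$ lie on the two sheets at one ramification point of $\hat\Sigma$. With Lemma \ref{lem:H} this gives, for all open charges and all $\xi\in\cH$,
\begin{equation}\label{eq:basic}
|\lambda_a|\ge c\dist(z,\Delta)^{1/2},\qquad\Big|\,d\int_a\xi\,\Big|\le C|\xi|\,|\lambda_a| .
\end{equation}

Introduce symbols $X_a$. Put $X_aX_{a'}=X_{aa'}$ if $a'$ ends at the point of $\Sigma$ where $a$ starts, and $X_aX_{a'}=0$ otherwise. Adding to $a$ a small loop around a ramification point changes the sign of $X_a$.

We evaluate $X_a$ to the endomorphism $X_a(\eta)$ of $E^\sfl$ given by parallel transport of $\nabla^\cL+\eta$ along $a$ and its translates. Locally $X_a(\eta)$ is a multiple of a character $e_m$ times an elementary matrix. It is flat, and
\begin{equation}\label{eq:Xa}
|X_a(\eta)|=\exp\Big(-\re\int_a\eta\Big),\qquad X_a(\eta)^*=X_{a^{-1}}(-\bar\eta).
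\end{equation}
These monomials are the matrix generators of the extended tropical vertex group of \cite{Fan}.

\subsection{Scattering diagrams}

Fix a point $z_*\in B^\circ$. A phase $\vt$ is \emph{generic} if no non-zero limiting value of any $Z_a$ at a point of $\Delta\cup\{z_*\}$ lies in $e^{i\vt}\R$. This excludes countably many phases. For generic $\vt$, every charge with $e^{-i\vt}Z_a>0$ is open.

\begin{definition}
A \emph{ray} is given by a point $z\in B^\circ$, a charge $a$ at $z$ with $e^{-i\vt}Z_a>0$, and a multiplicity $\mu\in\mathbb Q$. Its support is the curve starting at $z$ along which $e^{-i\vt}Z_a$ stays real and increases. This number is the \emph{mass}.

From each $b\in\Delta$ there start three \emph{initial rays}, with mass $0$ and multiplicity $1$, along $\im(e^{-i\vt}x^{3/2})=0$. The charge of each is the clockwise half-turn around the ramification point with $e^{-i\vt}Z_a>0$.

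A \emph{scattering diagram} consists of the initial rays and of further rays, finitely many of which start below any given mass. Rays with the same starting point and charge are added.
\end{definition}

A ray is a gradient line of $\re(e^{-i\vt}Z_a)$. By genericity it never runs into $\Delta$, so by \eqref{eq:basic} it exists for all larger masses.

Crossing a ray from right to left acts by $\exp(\mu X_a)$. More precisely, fix $z\in B^\circ$. Each passage of a ray through $z$ determines an outgoing germ of half-curve and, unless the ray starts there, an incoming one. These germs are analytic, so the distinct ones are cyclically ordered. For such a germ $\mathfrak d$ let $f_{\mathfrak d}=\sum\pm\mu X_a$, summed over the passages which use it, with the sign $+$ for outgoing ones.

\begin{definition}
The diagram is \emph{consistent} if at every $z\in B^\circ$ the counterclockwise composition of the factors $\exp f_{\mathfrak d}$ equals $1$, in the completion with respect to mass.
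\end{definition}

No transversality is assumed, and rays may be tangent or overlap.

\section{The scattering diagram of a multi-section}\label{sec:trees}

\begin{theorem}\label{thm:diagram}
For generic $\vt$ there is a unique consistent scattering diagram $\fD_\vt$. There are $R_1$ and $C$, independent of $\vt$, such that
\begin{equation}\label{eq:count}
\sum_{\text{rays}}|\mu|\,e^{-R_1\cdot(\text{starting mass})}\le C .
\end{equation}
The charges on its rays satisfy
\begin{equation}\label{eq:support}
\Big|\int_a\xi\Big|\le C|\xi|\,|Z_a|\quad(\xi\in\cH),\qquad|\lambda_a|\le C(1+|Z_a|).
\end{equation}
\end{theorem}

The difficulty is that the initial rays have arbitrarily small mass, so scattering against them costs nothing. Lemma \ref{lem:deflect} will limit how often this can happen.

\subsection{Scattering at one point}

The following is the lemma of Kontsevich--Soibelman \cite{KS1}, with a bound on the coefficients. Take finitely many \emph{letters} at $z$, each carrying a charge with $e^{-i\vt}Z_a>0$. A \emph{word} is a composable sequence of letters. Its charge is open, so it has an outgoing half-curve. We work with series of words.

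\begin{lemma}\label{lem:joint}
There are unique numbers $c(\omega)\in\mathbb Q$, for the words $\omega$ of length $|\omega|\ge2$, with the following property. If the letters pass through $z$ and the terms $c(\omega)\omega$ start at $z$, the product around $z$ is $1$.

The number $c(\omega)$ does not depend on the letters which are absent from $\omega$. It vanishes if all the letters of $\omega$ lie on one germ of curve. Moreover $|c(\omega)|\le C_0^{|\omega|}$ for a universal constant $C_0\ge1$.
\end{lemma}

\begin{proof}
Let $s=\sum c(\omega)\omega$, and let $y$ be the sum of the letters. Each letter occurs once with each sign, so $\sum_{\mathfrak d}f_{\mathfrak d}=s$. The equation $\prod\exp f_{\mathfrak d}=1$ therefore says that $-s$ is the sum of the terms of degree at least two in the $f_{\mathfrak d}$. This determines $s$ by induction on length.

Uniqueness allows us to set any letters to zero. If all letters lie on one curve then $s=0$ is a solution, since $e^fe^{-f}=1$.

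Finally, the same induction shows that $s$ is dominated, word by word, by the solution $\mathsf s(y)$ of $\mathsf s=\sum_{j\ge2}(2y+\mathsf s)^j$. This is a convergent power series in $y$, and each word of length $k$ has coefficient $1$ in $y^k$.
\end{proof}

\subsection{Counting gradient trees}

We define \emph{tree rays} by induction. The initial rays have depth $0$. Suppose that passages of tree rays of depth at most $d$ through $z$, none of them a starting point, form a word $\omega$ whose letters do not all lie on one germ of curve. Then $\omega$ \emph{emits} a tree ray of depth at most $d+1$. It starts at $z$ with the charge of $\omega$, and its multiplicity is $c(\omega)$ times the product of the multiplicities. Different trees count as different tree rays. A tree with $n$ edges besides its outgoing ray has $|\mu|\le C_0^n$.

Fix a small $\delta_1>0$, and cut each tree ray into consecutive \emph{segments} along which the mass grows by $\delta_1$. By \eqref{eq:basic} segments have diameter $O(\delta_1^{2/3})$. The first segments of the initial rays are called \emph{light}, and all other segments \emph{heavy}. The light segments are pairwise disjoint in $B^\circ$.

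\begin{lemma}\label{lem:omin}
There is $N$, independent of $\vt$, such that two segments meet with distinct germs in at most $N$ points. The same holds for a segment and a short straight line.
\end{lemma}

\begin{proof}
Each segment lies in one of finitely many closed discs. We pass to the double cover if the disc is centred on $\Delta$. The forms $\lambda\,dz$ on the sheets then have primitives $f_i$ which are holomorphic near the disc. The segment lies in a set $\{\im(\alpha(f_j-f_i)+\beta z)=\gamma\}$ with $(\alpha,\beta,\gamma)\in\C^2\times\R$, and so does any line. Intersections of two such sets form a globally subanalytic family. In such a family the number of connected components is bounded \cite{DM}, and the points in question are isolated points of the intersection.
\end{proof}

A light charge is not composable with itself, so no word contains two adjacent light letters. A \emph{deflection} is an emission by a word with exactly one heavy letter. It replaces a charge $a$ by $a_0a$, $aa_0$ or $a_0aa_0$, where $a_0$ is light.

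\begin{lemma}\label{lem:deflect}
If $\delta_1$ is small, the mass grows by at least $\delta_1$ along any chain of five successive deflections.
\end{lemma}

\begin{proof}
Otherwise the chain traces a path within distance $O(\delta_1^{2/3})$ of one point $b\in\Delta$. The limit $\lambda_a(b)$ is the same for all its charges. If $\lambda_a(b)=0$, the ray is a leaf of the foliation which contains the three light segments, and it is never deflected.

So $|\lambda_a(b)|\ge c$. In the coordinate $x$, the direction of the path then stays within $1^\circ$ of a fixed direction. A chord which arrives at a light segment from another one makes an angle of at most $60^\circ$ with its outward direction. A chord which leaves it for another one makes an angle of at least $120^\circ$. Hence the chain changes light segment at most once.

Between two visits to the same light segment the path is almost parallel to it, so it does not wind around $b$. Multiplication by $a_0$ on one side moves that end of the charge to the other ramified sheet, and then it cannot be repeated on that side. So each light segment causes at most two deflections, and there are at most four in all.
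\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagram}]
Give a segment the weight $C_0^ne^{-R_1M}$, where $M$ is the mass at its start and $n$ is the number of edges as above. Let $W_d$ be the total weight of the heavy segments of depth at most $d$. For large $R_1$ all the segments of a ray together weigh at most twice its first one, so $W_0\le Ce^{-R_1\delta_1}$. In this proof $C$ does not depend on $R_1$.

A word with $j\ge2$ heavy letters has at most $j+1$ light ones, all on one light segment. Once the heavy segments are chosen, there are at most $C^j$ ways to insert the light letters and, by Lemma \ref{lem:omin}, to choose the point $z$. Masses add at $z$. So the rays of depth at most $d+1$ emitted by such words have total weight at most $\sum_{j\ge2}(CW_d)^j$.

Every other non-initial ray of depth at most $d+1$ arises by $\nu\ge1$ successive deflections, either from one of these rays or from the heavy part of an initial ray. A deflection is specified by the number $k\ge0$ of whole segments which the current ray traverses before it, and by one of at most $C$ further choices. The total increase in starting mass is at least $\delta_1\sum k$. By Lemma \ref{lem:deflect} it is also at least $\delta_1\lfloor\nu/5\rfloor$. Using the mean of the two bounds, deflections multiply the total weight by at most
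\[
\sum_{\nu\ge0}C^\nu\Big(\sum_{k\ge0}e^{-R_1\delta_1k/2}\Big)^{\nu}e^{-R_1\delta_1\lfloor\nu/5\rfloor/2},
\]
which is bounded for large $R_1$. Thus
\[
W_{d+1}\le C\Big(e^{-R_1\delta_1}+\sum_{j\ge2}(CW_d)^j\Big).
\]
For large $R_1$, induction gives $W_d\le2Ce^{-R_1\delta_1}$ for all $d$.

This proves \eqref{eq:count}. It also shows that finitely many tree rays start below any given mass. So the tree rays form a scattering diagram, which is consistent by Lemma \ref{lem:joint}. If two consistent diagrams differed, take a ray of least starting mass in their difference. The two products around its starting point would differ in that mass, which is impossible.

The integral $\int_a\xi$ vanishes near the start of an initial ray, and it is additive under emission. Along a ray its derivative is bounded by \eqref{eq:basic}. This proves the first inequality of \eqref{eq:support}. The second follows from $\lambda_a=\int_ad\lambda$, since $d\lambda\in\cH_0+dC^\infty(\Sigma,\C)$.
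\end{proof}

\begin{remark}\label{rmk:opposite}
The substitution $X_a\mapsto-X_{a^{-1}}$ preserves consistency. It takes the initial rays of phase $\vt$ to those of phase $\vt+\pi$, because a clockwise and a counterclockwise half-turn with the same endpoints have opposite symbols. By uniqueness it takes $\fD_\vt$ to $\fD_{\vt+\pi}$.
\end{remark}

\section{Holomorphic bundles from scattering diagrams}\label{sec:glue}

\begin{notation}
Fix $0<\epsilon_0<\pi/8$. Let $\cT_\vt$ be the set of forms \eqref{eq:eta} with
\[
|\varphi-\vt|<\pi/2-\epsilon_0,\qquad T>T_0,\qquad|\re\xi|<\epsilon T .
\]
We increase $T_0$ and decrease $\epsilon$ finitely many times. Constants may depend on $\epsilon_0$, but not on $\eta$.

We use finitely many convex discs $U$, with concentric discs $U^-\subset U\subset U^+$ of radii in the ratio $1:2:20$. The $U^-$ cover $B$ and carry a partition of unity $\chi_U$. We first choose a small \emph{branch disc}, round in the coordinate $x$, around each $b\in\Delta$. The forms in $\cH_0$ vanish over its enlargement. The remaining \emph{ordinary} discs are chosen much smaller, and keep away from $\Delta$.
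\end{notation}

\subsection{Local models}

Over an ordinary disc $U^+$ we set $M_U=(E^\sfl,D_\eta)$.

Over a branch disc we reglue the two ramified sheets along the three initial rays, using the factors $\exp X_a=1+X_a$. Let $s_0$ be a flat section on the sheet where the charge of the first ray starts. Let $s_1$ be its counterclockwise continuation to the other sheet. The monodromy of the sheets is $s_0\mapsto s_1\mapsto-s_0$, and the three factors compose to its inverse:
\[
\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
So the reglued flat bundle extends to a flat bundle $V$ of rank two on $U^+$. This is the model of \cite{Fuk,GMN3}. We let $M_U$ be the pull-back to $U^+\times\check F$ of the sum of $V$ and the other sheets.

The flat section on the sheet where the $k$th initial charge ends is unchanged across the $k$th ray. It defines a flat section $\psi_k$ of $V$. Between two consecutive rays, $\psi_k$ and $\psi_{k+1}$ span the two sheets. In particular $\psi_1,\psi_2,\psi_3$ are pairwise independent.

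Off the three rays $M_U$ equals $E^\sfl$, and we give it the same metric. If $\eta\in\cT_\vt\cap\cT_{\vt'}$, rotating the rays identifies the models for $\vt$ and $\vt'$. The identification is $1\pm X_a$ on the wedges swept out, and $1$ elsewhere. On these wedges $|X_a|\le e^{-cT|x|^{3/2}}$, so the metrics are uniformly equivalent.

In all cases $M_U$ is a sum of blocks $V_i$, one for each component of $\pi^{-1}(U^+)\subset\Sigma$. Accordingly $\End M_U$ is a sum of \emph{modes} $\Hom(V_i,V_j)e_m$, each a flat bundle on $U^+$ of rank at most four. For a section or a form, $\|\cdot\|$ denotes the sum over all modes of the supremum norms. It is submultiplicative.

\subsection{Gluing}

A point of $B^\circ$ is \emph{regular} if it lies on no ray. Regular points are dense, and $z_*$ is one of them.

\begin{prop}\label{prop:glue}
For $\eta\in\cT_\vt$ the diagram $\fD_\vt$ glues a holomorphic bundle $E_\vt(\eta)$ on $\check X_\eta$, depending holomorphically on $\eta$. It has holomorphic charts $\Phi_U\colon E_\vt(\eta)|_{U^+}\to M_U$ with
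\begin{equation}\label{eq:transition}
\|\Phi_{U'}\Phi_U^{-1}-1\|\le Ce^{-\delta T}
\end{equation}
on overlaps. Over each regular point $z$ it has a canonical identification $\iota_z$ with $E^\sfl$.
\end{prop}

\begin{proof}
Consider the passages of rays through $U^+$, leaving out the three initial arcs if $U$ is a branch disc. Their masses are bounded below by a constant which is fixed before the radius of $U$ is chosen. By \eqref{eq:support}, at the point of passage $\re\int_a\eta\ge(\sin\epsilon_0-C\epsilon)T|Z_a|$.

Extend $X_a(\eta)$ to a flat section of $\End M_U$ over $U^+$. By \eqref{eq:basic} and \eqref{eq:support}, transport over a distance $\ell$ changes the exponent in \eqref{eq:Xa} by at most $CT\ell(1+|Z_a|)$. In a branch disc we also conjugate by at most two bounded factors, which change $\lambda_a$ by a bounded amount. For small $\epsilon$ and small discs we get $\|X_a(\eta)\|\le Ce^{-cT|Z_a|}$.

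In the same way $\re(e^{-i\vt}Z_a)$ stays above half the mass throughout $U^+$. In particular none of these passages overlaps an initial arc, since its limit $Z_a(b)$ would then violate genericity.

Join regular points $z_0,z_1\in U^+$ by a general broken line with two edges. By Lemma \ref{lem:omin} it crosses each segment boundedly many times. By \eqref{eq:count} the sum of $|\mu|\,\|X_a(\eta)\|$ over the crossings is at most $Ce^{-\delta T}$. Hence the ordered product $\Theta^U_{z_1z_0}$ of the wall factors converges absolutely to a flat automorphism of $M_U$, and $\|\Theta^U_{z_1z_0}-1\|\le Ce^{-\delta T}$.

The product does not depend on the path. Indeed, take a loop and keep only the parts of rays of mass at most $M$. The diagram is now finite, and the product along the loop is a product of conjugates of products around single points. By consistency it differs from $1$ only by monomials with $\re(e^{-i\vt}Z_a)\ge M/2-C$. Letting $M\to\infty$, the absolutely convergent series for the whole product reduces to $1$.

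Choose a regular point $z_U$ in each disc. For a regular point $z\in U^+\cap U'^+$ let $j_z\colon M_U\to M_{U'}$ be the flat isomorphism over the overlap which is the identity of $E^\sfl$ near $z$. Overlaps keep away from $\Delta$, so $\|j_z-1\|\le Ce^{-\delta T}$. Define
\[
\Phi_{U'}\Phi_U^{-1}=(\Theta^{U'}_{zz_{U'}})^{-1}\,j_z\,\Theta^U_{zz_U}.
\]
This is independent of $z$, by path independence. Taking $z$ in a triple overlap gives the cocycle condition. Finally $\iota_z=\Theta^U_{zz_U}\Phi_U$, evaluated over $z$, is independent of $U$.
\end{proof}

The same formula identifies the bundles obtained from two covers, when $T$ is large. By Remark \ref{rmk:opposite} and \eqref{eq:Xa}, the metric of $E^\sfl$ induces a perfect sesquilinear pairing
\begin{equation}\label{eq:pairing}
E_\vt(\eta)\times E_{\vt+\pi}(-\bar\eta)\to\C .
\end{equation}
It is compatible with $D$, with the charts and with $\iota_z$.

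\section{Relation with the $2d$-$4d$ wall-crossing formula}\label{sec:wcf}

Let $\vt<\vt'<\vt+\pi$ be generic. Objects attached to $\vt'$ carry a prime. For $\kappa\in\cH_0$ with $|\kappa|\le1$, the models for $(\vt,\eta)$ and $(\vt',\eta+\kappa)$ have the same underlying bundle, and their operators differ by $\kappa$. By \eqref{eq:transition},
\[
\Pi(\kappa)=\sum_U\chi_U\,\Phi_U'^{-1}\Phi_U\colon E_\vt(\eta)\to E_{\vt'}(\eta+\kappa)
\]
is a smooth isomorphism. We correct it to a holomorphic one. We write $\|a\|$ for the norm of the functional $\int_a$ on $\cH$.

\begin{theorem}\label{thm:wcf}
For $\eta\in\cT_\vt\cap\cT_{\vt'}$ there are $\kappa=\kappa_{\vt'\vt}(\eta)\in\cH_0$ and a holomorphic isomorphism
\[
A_{\vt'\vt}=\Pi(\kappa)\,g\colon E_\vt(\eta)\to E_{\vt'}(\eta+\kappa),\qquad|\kappa|+\|g-1\|\le Ce^{-\delta T}.
\]
Put $K(\eta)=\eta+\kappa$, and put $S(z,\eta)=\iota_z'A_{\vt'\vt}\iota_z^{-1}$ for $z$ regular for both phases. Normalise $A_{\vt'\vt}$ by $\int_{\check F}\log\det S(z_*,\eta)=0$. Then the following hold.
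\begin{enumerate}
\item The pair $(\kappa,g)$ is unique in a fixed neighbourhood of $(0,1)$, and it is holomorphic in $\eta$.
\item The functions $\kappa$ and $S(z,\cdot)-1$ are convergent series in the monomials $X_a(\eta)$, where only closed charges occur in $\kappa$. All charges which occur satisfy $\vt\le\arg Z_a\le\vt'$ and $\|a\|\le C|Z_a|$.
\item The map $K$ preserves the intersection form on each affine space $\eta+\cH_0$.
\item If $\vt<\vt'<\vt''<\vt+\pi$, then $K_{\vt''\vt}=K_{\vt''\vt'}K_{\vt'\vt}$ and $A_{\vt''\vt}=A_{\vt''\vt'}A_{\vt'\vt}$. For $z_0,z_1$ in an ordinary disc,
\begin{equation}\label{eq:wcf}
S(z_1,\eta)\,\Theta_{z_1z_0}(\eta)=\Theta'_{z_1z_0}(K\eta)\,S(z_0,\eta),
\end{equation}
where each $S(z_i,\eta)$ is extended over the disc as a flat homomorphism.
\end{enumerate}
\end{theorem}

\begin{remark}
The pair $(K,S)$ is an automorphism of a torus together with a matrix, as in the extended tropical vertex group. Modulo charges of large mass, (2) and (4) write it as a finite ordered product of factors supported on single rays in $\C$. Equation \eqref{eq:wcf} says that this product is constant in $z$, except when a soliton crosses the boundary of the sector. This is the $2d$-$4d$ wall-crossing formula of \cite[\S2.3]{GMN2}, and it is the relation used in \cite{GMN3} to read BPS degeneracies from networks.
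\end{remark}

\subsection{Homotopy operators}

Fix $\eta$, and let $D$ be the flat operator on $\End E_\vt(\eta)$. The norm of a global section is the maximum of its norms in the charts. Sections are $C^1$ in each mode, and $1$-forms $\beta$ are continuous with $D\beta$ continuous. A function on $\pi^{-1}(U)\subset\Sigma$ acts diagonally on $M_U$, provided it is locally constant when $U$ is a branch disc.

\begin{lemma}\label{lem:local}
There is a linear operator $\mathbf H_U$, from $1$-forms on $U^+$ to sections of $\End M_U$ on $U$, such that
\[
\|\mathbf H_U\beta\|\le C\|\beta\|,\quad\|\beta-D\mathbf H_U\beta\|\le C\|D\beta\|,\quad\|\sigma-\mathbf H_UD\sigma-c_U\|\le Ce^{-\delta T}\|\sigma\| .
\]
The left sides are taken over $U$ and the right sides over $U^+$. Here $c_U=c_U(\sigma)$ is a locally constant function on $\pi^{-1}(U)$.
\end{lemma}

\begin{proof}
We treat one mode at a time, with uniform constants. All integrals along paths use parallel transport. We rescale so that $U$ has radius $2$.

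\emph{Scalars on a block, $m=0$.} Integrate from the centre, and let $c_U$ be the value at the centre.

\emph{Modes with $i\neq j$ or $m\neq0$.} The discs are small, so the numbers $\lambda_a$ of the mode have almost constant argument on $U^+$. Choose a unit vector $v$ on which $e^{-i\varphi}\lambda_a\,dz$ is positive at the centre. By \eqref{eq:basic}, transport over a distance $\ell$ in a direction within $\pi/4$ of $v$ has norm at most $Ce^{-cT\ell}$. This also holds in a branch disc, since a straight line crosses at most two initial rays.

Let $\mathbf H_U\beta$ be the integral along straight lines from the point $-10v$. The first two estimates follow from this bound and Stokes' theorem. The section $\sigma-\mathbf H_UD\sigma$ is the transport of $\sigma(-10v)$, which gives the third.

\emph{The traceless part $\mathfrak{sl}(V)$, $m=0$.} Rotate the three rays to the phase $\varphi$, and call their union the tripod. On each of the three sectors use the coordinate $y=y_1+iy_2=\pm\frac43e^{-i\varphi}x^{3/2}$, with $y_2\ge0$. There $\mathfrak{sl}(V)$ has an orthogonal flat frame with norms $1$ and $e^{\pm Ty_1}$.

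Along the $k$th leg, the coefficient of the growing vector of this frame is a multiple of $l_k(\sigma)=\psi_k\wedge\sigma\psi_k$. The $\psi_k$ are pairwise independent, so $l_1,l_2,l_3$ form a basis of $\mathfrak{sl}(V)^*$. Hence $\beta$ has a unique primitive $\sigma'$ on the tripod such that $l_k(\sigma')=0$ at the point $o_k$ of radius $10$ on the $k$th leg.

Integrating inwards from $o_k$ bounds the growing component along that leg by $C\|\beta\|$. The three bounds together control $\sigma'$ at the centre. Integrating outwards then bounds the other two components along each leg.

Extend $\sigma'$ to $\mathbf H_U\beta$ by integrating along the lines $y_1=\text{const}$, on which transport is isometric. This gives the first estimate. By Stokes' theorem,
\[
\beta-D\mathbf H_U\beta=\Big(\int_0^{y_2}D\beta(\partial_{y_2},\partial_{y_1})\,dy_2\Big)dy_1 .
\]
The integrand is at most $C|y|^{-2/3}\|D\beta\|$. So this form is bounded by $C\|D\beta\|$, is continuous, and vanishes on the tripod. This gives the second estimate.

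Finally $\sigma-\mathbf H_UD\sigma$ is flat, and its coordinates $l_k$ are those of $\sigma(o_k)$. On $U$ its norm is at most $C\exp\big(T\max_U|y_1|-T|y_1(o_k)|\big)\|\sigma\|$. This gives the third estimate.
\end{proof}

For $\kappa\in\cH_0$ put $\tilde\kappa=\sum_U\chi_U\Phi_U^{-1}\kappa\,\Phi_U$. In each chart it equals $\kappa$ up to $O(e^{-\delta T}|\kappa|)$.

\begin{lemma}\label{lem:global}
\emph{(a)} For every global $1$-form $\beta$ there are a section $\sigma$ and $\kappa\in\cH_0$, linear in $\beta$, with
\[
\|\sigma\|+|\kappa|\le C\|\beta\|,\qquad\|\beta-D\sigma-\tilde\kappa\|\le C\big(\|D\beta\|+e^{-\delta T}\|\beta\|\big).
\]
\emph{(b)} If $\int_{\check F}\tr\sigma(z_*)=0$, then $\|\sigma\|+|\kappa|\le C\|D\sigma+\tilde\kappa\|$.
\end{lemma}

\begin{proof}
The components of the sets $\pi^{-1}(U^-)$ are discs covering $\Sigma$. Their finite \v Cech complex computes $H^0(\Sigma,\C)$ and $H^1(\Sigma,\C)$.

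(a) Write $\approx$ for equality up to $C(\|D\beta\|+e^{-\delta T}\|\beta\|)$. Put $\sigma_U=\mathbf H_U\beta$. Then $D(\sigma_U-\sigma_{U'})\approx0$ on $U\cap U'$.

One of the two discs is ordinary, and we use its chart. Each point of $U^-\cap U'^-$ is the end of a segment of fixed length in $U\cap U'$ with any given direction. For each non-scalar mode take the contracting direction $v$. This shows that $\sigma_U-\sigma_{U'}\approx c_{UU'}$ on $U^-\cap U'^-$, where $c_{UU'}$ is a locally constant function of size $C\|\beta\|$.

By \eqref{eq:transition} the \v Cech coboundary of $(c_{UU'})$ is $\approx0$. So $(c_{UU'})$ is $\approx$ a cocycle. This means that $c_{UU'}\approx f_U-f_{U'}$, where the $f_U$ are primitives on $\pi^{-1}(U)$ of one form $\kappa\in\cH_0$, and $|f_U|+|\kappa|\le C\|\beta\|$. The sections $\sigma_U-f_U$ now agree on overlaps up to $\approx$. Hence $\sigma=\sum\chi_U(\sigma_U-f_U)$ satisfies $D\sigma\approx\beta-\tilde\kappa$.

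(b) Now let $\approx$ mean equality up to $C\|D\sigma+\tilde\kappa\|+Ce^{-\delta T}(\|\sigma\|+|\kappa|)$. Take primitives $f_U$ of $\kappa$ with $|f_U|\le C|\kappa|$. By Lemma \ref{lem:local}, $\sigma+f_U\approx c_U$. Thus $f_U-f_{U'}\approx c_U-c_{U'}$, and therefore $\kappa\approx0$. It follows that $c_U\approx c_{U'}$ on overlaps. Since $\Sigma$ is connected, $\sigma$ is $\approx$ a scalar, and the condition on the trace gives $\sigma\approx0$. For large $T$ the exponentially small term can be absorbed.
\end{proof}

\subsection{Proof of the wall-crossing formula}

\begin{proof}[Proof of Theorem \ref{thm:wcf}]
Since $\sum d\chi_U=0$, the estimate \eqref{eq:transition} gives
\begin{equation}\label{eq:alpha}
\Pi(\kappa)^{-1}D'\,\Pi(\kappa)=D+\tilde\kappa+\alpha(\kappa),\qquad\|\alpha(\kappa)\|\le Ce^{-\delta T}.
\end{equation}
The form $\alpha$ is holomorphic in $\kappa$, so its derivative satisfies the same bound for $|\kappa|\le1/2$. We must solve $\beta(g,\kappa)=0$, where
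\[
\beta(g,\kappa)=Dg+(\tilde\kappa+\alpha(\kappa))\,g .
\]
Both operators are flat, so $D\beta=-(\tilde\kappa+\alpha(\kappa))\wedge\beta$.

Suppose that $\|g-1\|+|\kappa|\le c_1$. Apply Lemma \ref{lem:global}(a) to $\beta$, obtaining $(\sigma,\kappa_1)$. Then
\[
\|\beta(g-\sigma,\kappa-\kappa_1)\|\le C(c_1+e^{-\delta T})\,\|\beta(g,\kappa)\|\le\tfrac12\|\beta(g,\kappa)\|
\]
if $c_1$ is small and $T$ is large. We start from $\beta(1,0)=\alpha(0)$ and iterate. The iterates converge to a solution with the stated bound, and it is smooth by ellipticity.

(1) Given two solutions in this neighbourhood, rescale one so that their mean traces over $z_*$ agree. Subtracting the two equations gives
\[
\|D(g_1-g_2)+\tilde\kappa_1-\tilde\kappa_2\|\le C(c_1+e^{-\delta T})\big(\|g_1-g_2\|+|\kappa_1-\kappa_2|\big).
\]
They coincide by Lemma \ref{lem:global}(b). The paths chosen in Lemmas \ref{lem:local} and \ref{lem:global} for one form $\eta_0$ work for all $\eta$ with $|\eta-\eta_0|<1$. With these paths fixed, every iterate is holomorphic in $\eta$, and so is the limit.

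(4) The composition law follows from uniqueness. Equation \eqref{eq:wcf} follows from the formula $S(z,\eta)=\Theta'_{zz_U}(\Phi'_UA_{\vt'\vt}\Phi_U^{-1})\Theta_{zz_U}^{-1}$.

(2) We use Fourier series on tube domains, in the spirit of \cite{KS2}. Suppose that $\eta_1-\eta$ is imaginary and has periods in $2\pi i\Z$ over all closed charges. Then $\eta_1-\eta=d\log u+i\pi^*\beta_0$, where $u\colon\hat\Sigma\to U(1)$ and $\beta_0$ is a constant real form on $B$. The form $\beta_0$ affects neither the $X_a$ nor the operator $D$ on endomorphisms. Multiplication by $u^{-1}$ covers a translation along the fibres $\check F$. It preserves all norms and conjugates $X_a(\eta)$ to $X_a(\eta_1)$.

By uniqueness, $\kappa$ is invariant under these shifts of $\eta$. So is each Fourier coefficient of each entry of $S(z,\eta)$, after division by a monomial $X_a(\eta)$ with the same endpoints. By Lemma \ref{lem:H} the periods over closed charges form a discrete group of functionals. Hence these holomorphic functions have Fourier series in the closed monomials, which converge on the tube domain $\cT_\vt\cap\cT_{\vt'}$.

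For fixed $z$ both $\kappa$ and $S-1$ are $O(e^{-\delta T})$. The coefficient of $X_a$ is therefore at most $C\exp(-\delta T+\re\int_a\eta)$ for every $\eta$ in the domain. Letting $T\to\infty$, it vanishes unless
\[
\re(e^{-i\varphi}Z_a)\ge\delta+\epsilon\|a\|
\]
for all the allowed $\varphi$. By uniqueness the series do not depend on $\epsilon_0$. Letting $\epsilon_0\to0$ gives $\vt\le\arg Z_a\le\vt'$.

(3) Pair the Kodaira--Spencer classes of the family $E_\vt(\eta)$ in two directions $\kappa_1,\kappa_2\in\cH_0$, by integrating the trace of their product over $B$ and averaging over $\check F$. By \eqref{eq:alpha} with $\vt'=\vt$, the result is $\int_\Sigma\kappa_1\wedge\kappa_2+O(e^{-\delta T})$. It is holomorphic and periodic on $\cT_\vt$. As in (2), the error is a series in closed charges with $\arg Z_a=\vt$, and there are none. So the pairing is the intersection form, for both phases. An isomorphism of families preserves it.
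\end{proof}

Uniqueness and the pairing \eqref{eq:pairing} also give
\begin{equation}\label{eq:reality}
\kappa_{\vt'+\pi,\vt+\pi}(-\bar\eta)=-\overline{\kappa_{\vt'\vt}(\eta)},\qquad A_{\vt'+\pi,\vt+\pi}(-\bar\eta)^*\,A_{\vt'\vt}(\eta)=1 .
\end{equation}

\section{Instantons from the Riemann--Hilbert problem}\label{sec:inst}

\subsection{The integral equations}

\begin{notation}
Choose $\vt_0$ so that the four phases $\vt_k=\vt_0+k\pi/2$ are generic. Let $\cS_k$ be the sector $|\arg\zeta-\vt_k|<3\pi/8$ in $\C^*$, and let $\ell_k\subset\cS_k\cap\cS_{k+1}$ be the ray $\arg\zeta=\vt_k+\pi/4$. Write $\kappa_k,A_k,S_k$ for the data of Theorem \ref{thm:wcf} from $\vt_k$ to $\vt_{k+1}$. From now on, regular means regular for all four phases.
\end{notation}

The Riemann--Hilbert problem of Gaiotto--Moore--Neitzke asks for the following holomorphic functions on $\cS_k$:
\begin{itemize}
\item functions $\xi_k(\zeta)\in\cH_0$ with $|\xi_k|\le1$;
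\item for regular $z$, automorphisms $Y_k(z,\zeta)$ of $E^\sfl$ over $\{z\}\times\check F$, which are bounded in $\zeta$ together with their inverses.
\end{itemize}
With $\eta_k=\eta_\zeta+\xi_k(\zeta)$, they must satisfy
\begin{equation}\label{eq:RH}
\xi_{k+1}=\xi_k+\kappa_k(\eta_k),\qquad Y_{k+1}\,S_k(z,\eta_k)=Y_k,\qquad\xi(0)+\xi(\infty)=0 .
\end{equation}

For holomorphic functions $f_k$ on $\cS_k\cap\cS_{k+1}$ put
\[
(\cI f)(\zeta)=\frac1{4\pi i}\sum_k\int_{\ell_k}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\,f_k(\zeta').
\]
Let $(\cI f)_k$ be its continuation to $\cS_k$ from the quadrant between $\ell_{k-1}$ and $\ell_k$. Then $(\cI f)_{k+1}-(\cI f)_k=f_k$. Rotating the contours away from $\zeta$ shows that
\begin{equation}\label{eq:cauchy}
\sup|\cI f|\le C\sup\,(|\zeta|+|\zeta|^{-1})\,|f| .
\end{equation}
When the right side is finite, $\cI f$ has opposite limits at $0$ and $\infty$, and by Liouville's theorem any bounded family with jumps $f_k$ is $\cI f$ plus a constant.

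So the limits of $\xi$ and $Y$ at $0$ and $\infty$ exist and do not depend on $k$. Given $\xi$, the solution $Y$ is unique up to a left factor which is constant in $\zeta$. With the normalisation $Y(0)+Y(\infty)=2$, the problem \eqref{eq:RH} becomes
\begin{equation}\label{eq:integral}
\xi=\cI\big(\kappa_k(\eta_\zeta+\xi_k)\big),\qquad Y=1+\cI\big(Y_k\,(S_k(z,\eta_k)^{-1}-1)\big).
\end{equation}

\begin{theorem}\label{thm:main}
There is $R_0$ such that the following hold for all $R\ge R_0$ and all $\cL$.
\begin{enumerate}
\item The problem \eqref{eq:RH} has a solution, and $\xi$ is unique. The first equation of \eqref{eq:integral} is solved by iteration, and so is the second when $R\dist(z,\Delta)^{3/2}\ge C$.
\item There is a Hermitian bundle $W$ on $\check X$ with a smooth anti-self-dual connection $\nabla$ such that $(W,\nabla_\zeta)\cong E_{\vt_k}(\eta_k)$ for $\zeta\in\cS_k$.
\item On $\check X_0$ this bundle is $\FM(\cN)$, where $\cN$ is $\cN(\cL)$ with $\xi(0)^{0,1}$ added to its $\bar\partial$-operator. Over every regular point its metric, relative to that of $E^\sfl$, is
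\[
h=Y(z,\infty)^{-1}\,Y(z,0).
\]
\item Every $\cN\in\mathrm{Pic}^{\mathsf g-1}(\Sigma)$ occurs for some $\cL$.
\end{enumerate}
\end{theorem}

\begin{remark}
By Theorem \ref{thm:wcf}(4) a solution for one $\vt_0$ gives a solution for any other, with the same limits at $0$ and $\infty$. Every $z\in B^\circ$ is regular for a suitable $\vt_0$.

Write $\sum_k(S_k-1)=\sum_ac_aX_a$. The part of $h-1$ which is linear in these coefficients, at $\xi=0$, is
\[
-\frac1{\pi i}\sum_ac_a\,K_0(2R|Z_a|)\,X_a(0),
\]
where $K_0$ is the Bessel function.
\end{remark}

Near $\Delta$ the jumps $S_k$ are not small. As usual for Riemann--Hilbert problems, we divide by a local solution there.

\subsection{The solution near a branch point}

Consider the two ramified sheets over the whole $x$-plane. We omit the scalar $\lambda_0$, which only twists everything by a line bundle. Let $n$ be a generator of $\cN(\cL)$ of norm $|x|^{-1/4}$. The frame $(x^{1/2}n,\,n)$ of $\pi_*\cL$ is orthogonal. After normalisation it extends $\pi_*\cL$ over $x=0$ as a Hermitian bundle. In this unitary frame, multiplication by $x^{1/2}dx$ is
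\[
\phi^\sfl=\begin{pmatrix}0&|x|^{1/2}\\x|x|^{-1/2}&0\end{pmatrix}dx .
\]

We use the fiducial solution of Hitchin's equations \cite[\S3]{MSWW}. There is a real function $\rho=\rho_1(R^{2/3}|x|)$ with the following properties. The function $\rho+\frac12\log|x|$ is smooth at $0$. The function $\rho_1(s)$ and its derivatives are $O(e^{-cs^{3/2}})$ at infinity. With $G=\diag(e^{\rho/2},e^{-\rho/2})$, the Higgs field $\phi=G\phi^\sfl G^{-1}$ and the unitary connection $\nabla^{\rm fid}$ with $(0,1)$ part $G\,\bar\partial^{\cL}G^{-1}$ are smooth on $\C$. Finally
\[
\nabla^{\rm fid}_\zeta=R\zeta^{-1}\phi+\nabla^{\rm fid}+R\zeta\phi^*
\]
is flat for every $\zeta$. The next lemma is the Stokes phenomenon of this solution, used in \cite{GMN2}. We need it with uniform estimates.

\begin{lemma}\label{lem:painleve}
Let $V$ be the model for $\vt_k$ and $\eta_\zeta$, where $\zeta\in\cS_k$. There is a unique flat isomorphism $\Gamma\colon V\to(\C^2,\nabla^{\rm fid}_\zeta)$ which tends to $1$ as $x\to\infty$. It is holomorphic in $\zeta$ and has determinant $1$. For each $s_0>0$, uniformly in $\zeta$,
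\[
|\Gamma-1|\le C_{s_0}e^{-cR|x|^{3/2}}\quad\text{if }R|x|^{3/2}\ge s_0,\qquad|\Gamma|\le Ce^{CT/R}\quad\text{everywhere}.
\]
For $x\ne0$ we have $\Gamma\to G$ as $\zeta\to0$.
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. A flat endomorphism of $V$ which tends to $0$ has trace zero and $l_1=l_2=l_3=0$, in the notation of Lemma \ref{lem:local}. So it vanishes, and this proves uniqueness.

For $|\zeta|\le2$ we have $G^{-1}\nabla^{\rm fid}_\zeta G=\nabla^\sfl_\zeta+P$, where
\[
P=\diag(\partial\rho,-\partial\rho)+\zeta\,\big(G^{-2}(\phi^{\sfl})^*G^2-(\phi^{\sfl})^*\big).
\]
The form $P$ is $O(e^{-c|x|^{3/2}})$ away from $0$, uniformly in $\zeta$. For $|\zeta|\ge1/2$ we conjugate by $G^{-1}$ instead and argue in the same way.

On the two sectors adjacent to the $j$th ray use the coordinate $y=Z_a/2$, where $a$ is its charge. Thus $|\arg y-\vt_k|\le\pi$. Put $q(y)=y/\zeta+\zeta\bar y$. The flat sections on the sheets are $e^{\mp q(y)}\mathbf e_\pm$, for a unitary frame $\mathbf e_\pm$, and $\psi_j=e^{-q(y)}\mathbf e_+$. We look for a flat section $\hat\psi_j=e^{-q(y)}G\mathbf u$ with $\mathbf u\to\mathbf e_+$. This means
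\[
\mathbf u_+(y)=1+\int_y^\infty(P\mathbf u)_+,\qquad\mathbf u_-(y)=\int_y^\infty e^{-2q(y'-y)}(P\mathbf u)_- .
\]
We integrate along the half-line of direction $\vt_k\pm\pi/16$, where the sign is that of $\arg y-\vt_k$. On it $|y'|\ge c(|y|+|y'-y|)$, and the kernel is at most $e^{-cT|y'-y|}$. So this Volterra equation has a solution $\mathbf u=\mathbf e_++O(e^{-c|y|})$ for $|y|$ bounded below. The solution is holomorphic in $\zeta$, and the estimate is uniform in $\zeta$.

Any two of these half-lines are joined far out by level segments of $\re q$, along which the integral of $|P|$ tends to $0$. Hence the solutions on the different half-lines are restrictions of one flat section $\hat\psi_j$.

The Wronskian $\hat\psi_j\wedge\hat\psi_{j+1}$ is flat. Letting $x\to\infty$ in the common sector, we see that it equals $\psi_j\wedge\psi_{j+1}$. So the $\hat\psi_j$ satisfy the same linear relation as the $\psi_j$, and $\Gamma\psi_j=\hat\psi_j$ defines $\Gamma$. The first estimate follows. The second follows from it by Gronwall's inequality on $|x|\le1$.

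As $\zeta\to0$ the kernel tends to $0$, so $\mathbf u_-\to0$. At $\zeta=0$ the form $P$ anticommutes with $\phi^\sfl$, so it is off-diagonal in the frame $\mathbf e_\pm$. Hence $\mathbf u_+\to1$, and $\Gamma\to G$.
\end{proof}

By uniqueness $\Gamma$ is compatible with rotation of the rays, and $\Gamma(-1/\bar\zeta)^*\Gamma(\zeta)=1$.

\subsection{Construction of the connection}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: the local system.} For $|\xi|\le2$ we have $|\kappa_k(\eta_\zeta+\xi)|\le Ce^{-\delta T}$, where $T=R(|\zeta|+|\zeta|^{-1})$. By \eqref{eq:cauchy} and Cauchy's estimate, the first equation of \eqref{eq:integral} is a contraction on $|\xi|\le1$ for large $R$. Its solution is $O(e^{-\delta R})$.

We have $\eta_{-1/\bar\zeta}=-\overline{\eta_\zeta}$. So \eqref{eq:reality} and uniqueness give $\xi_{k+2}(-1/\bar\zeta)=-\overline{\xi_k(\zeta)}$. We obtain bundles $E_k(\zeta)=E_{\vt_k}(\eta_k)$, isomorphisms $A_k\colon E_k\to E_{k+1}$, and compatible pairings of $E_k(\zeta)$ with $E_{k+2}(-1/\bar\zeta)$.

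By Theorem \ref{thm:wcf}, $S_k$ differs from the identification of the two models by $O(e^{-\delta T})$. Hence $S_k-1=O(e^{-\delta T}+e^{-cT\dist(z,\Delta)^{3/2}})$. This proves the claim about iterating the second equation.

\textbf{Step 2: an approximate solution.} Let $W$ be the extension of $E^\sfl$ to $\check X$ given by the unitary frames above. Over each disc it has an anti-self-dual connection $\nabla^U$. For an ordinary disc this is $\nabla^\sfl$. For a branch disc we replace the ramified block by the fiducial solution, with $\nabla_{\bar w}=\partial_{\bar w}+\lambda_0+\phi/dz$.

Define $\Pi_{k,U}\colon E_k\to W$ to be $\Phi_U$ over an ordinary disc and $(\Gamma\oplus1)\Phi_U$ over a branch disc. It takes $D$ to $\nabla^U_\zeta+\xi_k$, and it respects the pairings. By \eqref{eq:transition}, Theorem \ref{thm:wcf} and Lemma \ref{lem:painleve},
\begin{equation}\label{eq:param}
\Pi_{k,U}\Pi_{k,U'}^{-1}=1+O(e^{-\delta R}),\qquad\Pi_{k+1,U}A_k\Pi_{k,U}^{-1}=1+O(e^{-\delta T}),
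\end{equation}
uniformly in $\zeta$. In the second estimate the loss $e^{CT/R}$ caused by $\Gamma$ is absorbed for large $R$.

Each of the endomorphisms in \eqref{eq:param} intertwines two operators of the form $\nabla^U_\zeta+\xi_k$. After rescaling, these are Cauchy--Riemann operators for a compact family of complex structures, with coefficients bounded uniformly in $\zeta$. The two operators differ by a term which satisfies the same bound in every $C^l$. By interior elliptic estimates, \eqref{eq:param} holds in every $C^l$, up to powers of $R$.

Put $\Pi_k=\sum_U\chi_U\Pi_{k,U}$ and $J_k=\Pi_{k+1}A_k\Pi_k^{-1}$. Then $\Pi_k$ is an isomorphism, and
\[
J_k-1=\sum_U\chi_U\big(\Pi_{k+1,U}A_k\Pi_{k,U}^{-1}-1\big)\Pi_{k,U}\Pi_k^{-1}=O(e^{-\delta T})
\]
on all of $\check X$, with all derivatives.

\textbf{Step 3: the exact solution.} At each point of $\check X$ we solve $Q=1+\cI(Q_k(J_k^{-1}-1))$ by a Neumann series. Then $Q_k=1+O(e^{-\delta R})$ and $Q_{k+1}J_k=Q_k$. Differentiating the equation shows that $Q_k$ is smooth on $\check X$, with derivatives bounded uniformly in $\zeta$. The isomorphisms $\Psi_k=Q_k\Pi_k\colon E_k\to W$ satisfy $\Psi_{k+1}A_k=\Psi_k$.

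We now argue as in Ward's correspondence \cite{War}. The operator $\Psi_kD\Psi_k^{-1}$ on $W$ is independent of $k$, so it is holomorphic in $\zeta\in\C^*$. Over $U$ it is the conjugate of $\nabla^U_\zeta+\xi_k$ by $G_U=\Psi_k\Pi_{k,U}^{-1}$. The map $G_U$ and its inverse are bounded in every $C^l$, uniformly in $\zeta$.

The difference of this operator and $\nabla^U_\zeta$ is therefore of order zero. Its $dz$ component is $O(1+|\zeta|^{-1})$ and its $d\bar z$ component is $O(1+|\zeta|)$. By Liouville's theorem these components are affine in $\zeta^{-1}$ and in $\zeta$ respectively. Hence $\Psi_kD\Psi_k^{-1}=\nabla_\zeta$ for a unique smooth connection $\nabla$. It is anti-self-dual because $D^2=0$.

The pairing $\langle\Psi_k(\zeta)^{-1}s,\Psi_{k+2}(-1/\bar\zeta)^{-1}s'\rangle$ on $W$ is independent of $k$ and holomorphic in $\zeta$. It differs from the metric of $W$ by $O(e^{-\delta R})$, so it is constant in $\zeta$. It is Hermitian by the symmetry $\zeta\mapsto-1/\bar\zeta$, and hence positive. It is preserved by $\nabla$, because \eqref{eq:pairing} is compatible with $D$. We give $W$ this metric, which proves (2).

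For regular $z$ put $Y_k=\Psi_k\iota_z^{-1}=G_U\cdot\Pi_{k,U}\iota_z^{-1}$. By Lemma \ref{lem:painleve} it is bounded with bounded inverse, and it satisfies \eqref{eq:RH}. This completes (1).

\textbf{Step 4: the limit $\zeta\to0$.} Along a sequence $\zeta\to0$, each $G_U$ converges in $C^\infty$ to an automorphism $G_U(0)$. It takes $(\nabla^U)^{0,1}+\xi(0)^{0,1}$ to $\nabla^{0,1}$ on $\check X_0$. Moreover $\Pi_{k,U}\iota_z^{-1}$ tends to $1$ over an ordinary disc, and to $G\oplus1$ over a branch disc.

So $Y(z,0)$ extends from the dense set of regular points to a holomorphic isomorphism from $\FM(\cN)$ to $(W,\nabla^{0,1})$ over $B^\circ$. Near $\Delta$ it equals $G_U(0)(G\oplus1)$. The map $G$ takes $(x^{1/2}n,\,n)$ to a smooth frame, since $\rho+\frac12\log|x|$ is smooth. Hence the isomorphism extends over $\Delta$.

By the definition of the metric, $Y(z,0)^*Y(z,\infty)=1$. The pulled-back metric is therefore $Y(z,0)^*Y(z,0)=Y(z,\infty)^{-1}Y(z,0)$. This expression is unchanged by a constant left factor, which proves (3).

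Changing $\cL$ amounts to adding an imaginary element of $\cH_0$ to $\eta$, so $\xi(0)$ depends continuously on $\cL$. Scaling $\xi(0)$ to zero deforms the map $\cL\mapsto\cN$ to the homeomorphism $\cL\mapsto\cN(\cL)$ of compact tori. So it is surjective, which proves (4).
\end{proof}

\subsection{Stability}

Theorem \ref{thm:main} concerns the local system corrected by $\xi_k$. The bundle glued from $\cL$ itself is also stable.

\begin{prop}\label{prop:stable}
Let $\vt$ be generic, $|\zeta|=1$ and $|\arg\zeta-\vt|<3\pi/8$. For $R\ge R_0$ the bundle $E_\vt(\eta_\zeta)$ is slope stable on $(\check X_\zeta,g_R)$.
\end{prop}

\begin{proof}
Transport the bundle to $W$, with its original metric, by the map $\sum\chi_U\Pi_U$ of Step 2 with $\xi=0$. By the first estimate of \eqref{eq:param}, its Chern connection $\nabla'$ differs from $\nabla^U$ by $O(e^{-\delta R})$ in $C^1$. So the contraction $\mathsf K$ of its curvature with the K\"ahler form is $O(e^{-\delta R})$. The degree is zero, since $W$ carries an anti-self-dual connection.

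Suppose that a saturated subsheaf of rank strictly between $0$ and $r$ has non-negative degree, and let $p\in L^2_1$ be the orthogonal projection onto it. By the Chern--Weil formula \cite[Lemma 3.2]{Sim}, its degree is a positive multiple of $\int\tr(ip\,\mathsf K)-\int|\bar\partial p|^2$. Since $p$ is self-adjoint, we get $\|\nabla'p\|_{L^2}=O(e^{-\delta R})$.

Let $B'$ be the complement of the branch discs. Over $B'$ we may replace $\nabla'$ by $\nabla^\sfl$. The derivative $\nabla^\sfl_{\bar w}$ multiplies each mode of $p$ by its $\lambda_a$. By \eqref{eq:basic} it controls all modes except the diagonal ones with $m=0$. These form a function on the connected surface $\pi^{-1}(B')$, whose gradient is exponentially small.

By the Poincar\'e inequality $p$ is exponentially close to a scalar in $L^2(B'\times\check F)$. But at almost every point $p$ has both eigenvalues $0$ and $1$. This is a contradiction for large $R$.
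\end{proof}

\end{document}
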